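\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Regular reflection in Newtonian and relativistic potential flow with arbitrary convex equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A plane shock running into a corner may be reflected regularly. We determine exactly when a local weak regular reflection extends to a global self-similar one. The result holds for Newtonian and for relativistic potential flow, for every convex equation of state with unbounded enthalpy, and for all shock strengths, incident directions and corner angles. In the Newtonian polytropic case it contains Elling's theorem, without its sonic, Mach number and envelope hypotheses.
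\end{abstract}

\section{Introduction}

\subsection{The reflection problem}

In regular reflection (RR) an incident and a reflected shock meet on a wall. Near that point the flow consists of three constant states, which are found by algebra. The hard question is whether this local pattern is part of a flow in the whole corner.

Elling \cite[Theorem 1]{E10} gave a positive answer for polytropic potential flow when the reflected shock emanates down and to the left. He assumed that the flow behind it is supersonic, that the flow ahead of it has normal Mach number at most one at the wall, and that a certain curve, the envelope, avoids the wall and a sonic circle.

The global existence theorems known to us all concern Newtonian gas with $p=\rho^\gamma$. For other pressure laws the sound speed need not be monotone and the shock polar need not be convex. For relativistic fluids we know of no global construction. We show that one criterion governs all these cases.

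\subsection{Results}

Fix $\kappa\le0$ and consider
\begin{equation}\label{pf}
\big(\rho(1+\kappa\phi_t)\big)_t+\nabla\cdot(\rho\nabla\phi)=0,\qquad
\pi(\rho)=-\phi_t-\tfrac12|\nabla\phi|^2-\tfrac\kappa2\phi_t^2,
\end{equation}
with $1+\kappa\phi_t>0$. The pressure $p$ is smooth on $(0,\bar\rho)$, where $\bar\rho\le\infty$, and $\pi'=p'/\rho$. We assume
\begin{equation}\label{eos}
p>0,\quad c^2:=p'>0,\quad (\rho c)'>0,\quad \pi(\bar\rho-)=\infty,\quad 1-2\kappa\pi>0 .
\end{equation}
The third condition is convexity of $p$ as a function of $1/\rho$.

For $\kappa=0$ this is ordinary potential flow. For $\kappa<0$ it is relativistic potential flow \cite{Ch} with light speed $|\kappa|^{-1/2}$. For example, if $\kappa=-1$, then $\phi-t$ is the relativistic potential, $h=\sqrt{1+2\pi}$ is the specific enthalpy and $\rho h$ is the particle density. Conditions \eqref{eos} hold for polytropic gas with $\gamma\ge1$, for mixtures $p=\sum A_i\rho^{\gamma_i}$ of these, for covolume gas, and for the radiation fluid.

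The walls are $\hat A=(-\infty,0]\times\{0\}$ and $\hat B=[0,\infty)e_B$, where $e_B=(\cos\theta,\sin\theta)$ and $0<\theta<\pi$. Their outer normals are $n_A,n_B$. They meet in the corner $O$ and enclose the open convex sector $V$. We look for solutions $\phi=t\psi(\xi)$, $\xi=x/t$.

A \emph{local RR} consists of constant states $Q,I,R$ and two admissible plane shocks, the incident one from $Q$ to $I$ and the reflected one from $I$ to $R$. Both emanate from a point $\xi_R\in\hat B\setminus\{O\}$. The state $Q$ borders $\hat B$ beyond $\xi_R$, and $R$ borders it on the side of $O$. These two satisfy the slip condition on $\hat B$, and $I$ satisfies it on $\hat A$. The direction of the incident shock lies in $V$. The reflection point is slower than light: $1+\kappa|\xi_R|^2>0$.

Given $I$ and $\xi_R$, there is a weak and a strong reflected shock, which may coincide (Proposition \ref{polar}). Their downstream states have $\nabla\phi=\lambda_-e_B$ and $\nabla\phi=\lambda_+e_B$ respectively, with $\lambda_-\le\lambda_+$. Throughout, $R$ is the weak one. We put $u_R=\phi^I-\phi^R$ and write $L_R$ for the pseudo-Mach number of $R$ at $\xi_R$.

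If $L_R>1$, the reflected shock enters the sonic circle of $R$ at a point $\xi_C$. Let $P_R$ be the arc of that circle from $\xi_C$ to the wall, and $Z_R$ the closed triangle bounded by arc, shock and wall. If $L_R\le1$, put $P_R=Z_R=\{\xi_R\}$.

We speak of the \emph{attached case} if a steady oblique shock at $O$ can turn the flow $I$ onto $\hat B$. Then $W$ denotes the state behind the weak such shock, and $u_W,P_W,Z_W$ are defined in the same way. Otherwise $Z_W=\emptyset$. Let $Z=Z_R\cup Z_W$.

\begin{definition}\label{global}
A \emph{global RR} is a self-similar Lipschitz weak solution of \eqref{pf} in $V$, satisfying the slip condition, with the following structure.
\begin{enumerate}
\item[(a)] $\phi=\phi^Q$ between the incident shock and $\hat B$. Elsewhere $\phi=\phi^I-u$ with $u\ge0$.
\item[(b)] The set $\{u>0\}$ is cut off from $\overline V$ by a Lipschitz arc in $\{1+\kappa|\xi|^2>0\}$. The arc starts at $\xi_R$. It ends at $O$ in the attached case, and on $\hat A\setminus\{O\}$ otherwise.
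\item[(c)] $u=u_R$ on $Z_R$, and $u-u_R^+$ vanishes to first order at each point of $P_R$. The same holds for $W$.
\item[(d)] Outside $Z$ the arc is a smooth admissible shock. With $\Omega=\{u>0\}\setminus Z$, the function $u$ is smooth on $\overline\Omega\setminus(Z\cup\{O\})$. The pseudo-Mach number stays below $1$, uniformly on compact subsets of $\overline\Omega\setminus Z$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $\kappa\le0$ and assume \eqref{eos}. A local weak RR extends to a global RR if and only if
\begin{equation}\label{crit}
\lambda_-\ge0,\qquad\text{or}\qquad L_R\le1\ \text{ and }\ \lambda_+>0 .
\end{equation}
The initial data of this solution are the states $I$ and $Q$, separated by the ray from $O$ parallel to the incident shock.
\end{theorem}

\begin{remark}
The condition $\lambda_-\ge0$ says that the reflected shock emanates to the left or vertically down. So Theorem \ref{main} contains \cite[Theorem 1]{E10} and needs none of its three numbered hypotheses. The detachment angle itself is included.

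We do not prove uniqueness, and we do not treat reflection points at or above the speed of light. When \eqref{crit} fails, flows with additional shocks are not excluded.
\end{remark}

\subsection{Related work on constructing exact solutions}

For polytropic gas and vertical incident shocks, Chen and Feldman \cite{CF10,CF18} constructed global RR down to the detachment angle when $I$ is subsonic or sonic. For supersonic $I$ they reached a critical angle at which the shock may hit the corner. Uniqueness in their class is treated in \cite{CFX}. Flows with two sonic arcs occur in \cite{EL08,BCF,CCHLW}.

For other incident directions, Elling \cite{E09a} obtained transonic RR near the trivial straight one. In \cite{E09b} he proved non-existence in the transonic polytropic case when $\lambda_+<0$, and proposed the sign of $\lambda_+$ as the transition criterion. Section \ref{non} adapts the maximum principle arguments of \cite{E09b,E12}. Proposition \ref{polar} is due to him \cite{E22}. Local reflection of a relativistic shell is studied in \cite{GBRB}.

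The large-data constructions above use degree theory. We use Perron's method, introduced for free boundaries by Caffarelli \cite{Ca}, with subsonicity imposed as a gradient constraint. That the constraint is inactive is a nonsmooth form of the Elling--Liu ellipticity principle \cite{EL05,EL08}. Its proof combines the doubling of variables of Ishii and Lions \cite{IL} with the idea of following light rays from Bartnik and Simon \cite{BS}. The envelope comes from \cite{E10}; here it generates barriers, wherever it happens to end.

\subsection{Potential flow}

Let $M=\{t^2+\kappa|x|^2=1,\ t>0\}$ carry the metric $g=|dx|^2+dt^2/\kappa$, or $|dx|^2$ if $\kappa=0$. This is the plane of curvature $\kappa$. In the chart $\xi=x/t$ its geodesics are straight lines. Changes of inertial frame are isometries, so any point can be made the origin of such a chart.

From now on gradients, angles and the distance $d$ refer to $g$, unless a chart is named. Let $\sn''+\kappa\sn=0$, $\sn(0)=0$, $\sn'(0)=1$, and put $\cs=\sn'$, $\ct=\cs/\sn$.

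On $M$ put $\chi=\phi-|x|^2/(1+t)$, $z=\nabla\chi$, $\omega=1+\kappa\chi$ and $L=|z|/c$. Then \eqref{pf} becomes
\begin{equation}\label{ss}
\operatorname{div}(\rho z)+2\rho\omega=0,\qquad \pi(\rho)=-\chi-\tfrac\kappa2\chi^2-\tfrac12|z|^2 .
\end{equation}
The slip condition is $z\cdot n=0$. Define
\[
Hf=\nabla^2f+\kappa fg=t\,\partial_\xi^2(f/t),\qquad \A=g-c^{-2}z\otimes z .
\]
For smooth flows \eqref{ss} reads $\A:(H\chi+g)=0$. In terms of $u=\chi^I-\chi$ it reads $\A:Hu=0$.

We call $f$ \emph{affine} if $Hf=0$. Constant states satisfy $H\chi+g=0$. For such $f$ and $\chi$ the quantities
\[
\|f\|^2=|\nabla f|^2+\kappa f^2,\qquad [\chi,f]=z\cdot\nabla f+\omega f
\]
are constant. In particular $z\cdot n$ is constant along every line.

A constant state is radial about a \emph{center} $v$, its velocity. At distance $r$ from $v$ the vector $z$ points to $v$, with $|z|=h\sn r$ and $\omega=h\cs r$, where $h=\sqrt{1-2\kappa\pi}$. Below, $r$ is always the distance from $v_I$.

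Let $\B=\pi+c^2/2$, so that $\B'=c(\rho c)'/\rho>0$. The range of $\B$ contains that of $\pi$. Indeed, if $\B\ge\pi(\rho_1)$ near $\rho=0$, then $\rho^2(\pi(\rho_1)-\pi)$ is nonincreasing there. Then $\rho c$ is bounded away from zero, contradicting $p>0$.

So for $\chi\le\max\chi^I$ the equation $\B(\rho_*)=-\chi-\kappa\chi^2/2$ defines a strictly decreasing function $\rho_*(\chi)$. With $c_*=c(\rho_*)$, we have $L\le1$ if and only if $|z|\le c_*(\chi)$.

Given a positive function $a(\chi)\le c_*(\chi)$, introduce $w=\int d\chi/a$ and write $a'=da/dw$. The constraint $|z|\le a$ becomes $\Lambda:=|\nabla w|\le1$, and
\begin{equation}\label{weq}
\A:(H\chi+g)=a\,(\A:\nabla^2w+\ct\RR),\qquad
a\ct\RR=\omega+(1-L^2)(\omega+a'\Lambda^2).
\end{equation}
The second formula defines $\RR(w,\Lambda)$ for $\Lambda$ near $1$. For $a=c_*$ and $\Lambda=1$, differentiation gives
\begin{equation}\label{gnl}
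\omega+a'=\frac{\omega c^2}{\rho\B'}>0,\qquad
1+\partial_w\RR=\frac{\omega(\omega+a')\sn^2\RR}{a^2}>0 .
\end{equation}
We only use compact ranges of $\chi$, and functions $a$ so close to $c_*$ in $C^2$ that both signs persist.

Along a line with unit direction $e$, a constant state has $\partial_e(z\cdot e-a)=-(\omega+a')$ wherever $z\cdot e=a$. Hence:
\begin{equation}\label{half}
\text{for a constant state, $\partial_ew-1$ can vanish only by crossing from $+$ to $-$.}
\end{equation}

We also need the second variation of length. Let $d(x,y)=\ell$, and displace $x,y$ by vectors whose components normal to the segment are $\alpha_x,\alpha_y$. Then
\[
\nabla^2d=\big((\alpha_x^2+\alpha_y^2)\cs\ell-2\alpha_x\alpha_y\big)/\sn\ell .
\]
In particular
\begin{equation}\label{jac}
\nabla^2d=(\sn\cs)(R+\ell)-(\sn\cs)(R)\quad\text{for }\alpha_x=\sn(R+\ell),\ \alpha_y=\sn R .
\end{equation}

\subsection{Potential flow shocks}

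Consider a shock with upstream state $I$ and downstream normal $n$. Put $\sigma=z_I\cdot n$. Downstream, $z=z_I-qn$ has normal component $\sigma_d=\sigma-q$. For every $\kappa$ the shock relations are
\[
\rho\sigma_d=\rho_I\sigma,\qquad \pi+\sigma_d^2/2=\pi_I+\sigma^2/2 ,
\]
and admissibility means $\rho>\rho_I$.

Thus $(\rho_I\sigma)^2$ is the mean of $(\rho c)^2$ over $[\rho_I,\rho]$ with weight $\rho^{-3}$. It follows that $\sigma>c_I$, that $\sigma_d<c$, and that $\sigma$ and $q$ increase to infinity with $\rho$. Write $\sigma=\Sigma(q)$ and $K(q)=q\Sigma(q)$. Then
\begin{equation}\label{dS}
q\Sigma'=\frac{\sigma(c^2-\sigma_d^2)}{c^2+\sigma\sigma_d},\qquad K(\mu q)\ge\mu K(q)\quad(\mu\ge1).
\end{equation}
The shock condition on the boundary of $\{u>0\}$ is $z_I\cdot\nabla u=K(|\nabla u|)$. A plane shock is an affine function $U$ with $[\chi^I,U]=K(\|U\|)$.

In the \emph{$I$-chart}, centered at $v_I$, a plane shock is a line $\xi\cdot\nu=s$. Continuity of $\omega$ and addition of velocities show that its downstream center is $\mathsf v(s)\nu$, where
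\[
\mathsf v(s)=\frac{s(1-\rho_I/\rho)}{1+\kappa s^2\rho_I/\rho}<s .
\]
This increases strictly with the strength and takes all values below light speed.

At a wall point, let $z_I$ have the component $m>0$ toward the wall and the component $X\ge0$ along it. A shock through that point, at angle $\beta$ from the direction of the latter component, has
\[
\sigma=X\sin\beta+m\cos\beta,\qquad z\cdot n_B=m-q\cos\beta .
\]
For $0<\beta<\pi/2$, therefore, $z\cdot n_B$ has the sign of $X(\beta)-X$, where
\[
X(\beta)=\big(\Sigma(m/\cos\beta)-m\cos\beta\big)/\sin\beta .
\]

\begin{proposition}\label{polar}
$X(\beta)$ decreases strictly from $\infty$ to a minimum and then increases strictly to $\infty$. So there are at most two reflected shocks $\beta_-\le\beta_+$. A reflected shock with $L\ge1$ lies on the decreasing branch.
\end{proposition}
\begin{proof}
The limits follow from $\Sigma(m)>m$ and $\Sigma(\infty)=\infty$. With $j=(\rho c/\rho_I)^2$, the derivative $X'$ has the sign of $G-1$, where
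\[
G=\tan^2\beta\,\frac{q\Sigma'}{\sigma_d}=\Big(\frac{q^2}{m^2}-1\Big)\frac{\sigma(j-\sigma^2)}{j\sigma_d+\sigma^3}.
\]
This increases with $j$, and $j$ increases with $\sigma$. Since $\sigma_d/\sigma$ decreases, the remaining contribution to $d\log G/d\sigma$ is at least
\[
\frac2{q\Sigma'}+\frac1\sigma-\frac{2\sigma}{j-\sigma^2}-\frac3\sigma=\frac{2\sigma^2}{\sigma_d(j-\sigma^2)}>0 .
\]
So $G$ is strictly increasing. If $L\ge1$, then $\sigma_d^2\cot^2\beta\ge c^2-\sigma_d^2$, and \eqref{dS} gives $G<1$.
\end{proof}

Reflected shocks have $\beta<\arctan(X/m)$, the angle of the normal shock. Up to that angle the strength increases with $\beta$.

In a local RR, the incident shock has a jump $q_Q$ and an angle $\beta_Q>\beta$, both angles being measured from the direction of $O$. The slip conditions give $m=q\cos\beta=-q_Q\cos\beta_Q$. Hence $m>0$ and $\beta<\pi/2<\beta_Q$.

\subsection{Envelope}

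Fix a point outside the sonic circle of $I$. Behind a shock through it, $|z|^2=|z_I|^2-2(\pi-\pi_I)$ decreases with the strength. For $a=c_*$, the equality $|z|=a$ holds exactly when $\rho=\rho_*(\chi^I)$. This strength increases with $r$, and the tangential component $T$ of $z$ satisfies $T^2=c^2-\sigma_d^2>0$.

We obtain two fields of shock tangents $\tau$, mirror images of each other, oriented by $T=z_I\cdot\tau>0$. Their integral curves are the counterclockwise and clockwise \emph{envelopes}. In polar coordinates $(r,\vartheta)$ about $v_I$ they solve $dr/d\vartheta=\pm f(r)$. A shock has $|z|\le a$ if and only if $|dr/d\vartheta|\le f(r)$.

Along an envelope, $r$ and $\sigma$ decrease. Let $D$ be the derivative along it and $D\tau=kn$. Then $D\sigma=-kT$, so $k>0$. By \eqref{dS},
\begin{equation}\label{Dz}
Dz+\omega\tau=-D(qn)=k\Big(\frac qTz+\iota n\Big),\qquad
\iota=\frac T{\Sigma'}-\frac{q\sigma_d}T=\frac{qc^2}{\sigma T}>0 .
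\end{equation}

Let $\hat w$ be the local solution of $|\nabla\hat w|=1$ with $\hat w=w^I$ and $\nabla\hat w=z/a$ on the envelope. Let $\hat u$ be the corresponding function $u$. Let $e'\perp z$ be the unit vector with $e'\cdot\tau>0$; then $e'\cdot n<0$. We have $\nabla^2\hat w=-\varkappa\,e'\otimes e'$ for some $\varkappa$. The $e'$ component of \eqref{Dz} is
\[
(\omega-a\varkappa)\,\tau\cdot e'=k\iota\,n\cdot e'<0 .
\]
Therefore
\begin{equation}\label{env}
\varkappa>\ct\RR,\qquad\text{that is,}\qquad \A:H\hat u>0 .
\end{equation}
On a compact range of $r$ outside the sonic circle, all these signs persist when $a$ is close to $c_*$ in $C^2$.

\section{Construction of the flow}

Assume \eqref{crit}. We take the largest subsolution that lies below an explicit obstacle and satisfies $|z|\le a$, with $a$ slightly below $c_*$. Barriers built from envelopes give it the right values at $Z$. We then show that the constraint plays no role, first in the interior and then on the shock.

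Besides the strong maximum principle, Hopf's lemma, and the De Giorgi--Nash and Schauder estimates, we quote three results.
\begin{enumerate}
\item[(T1)] \cite[Theorem 3.2]{CIL}. Let $w$ be continuous, let $\Psi\in C^2$, and let $w(y)-w(x)-\Psi(x,y)$ have an interior maximum. Then there are a limiting superjet $(\nabla_y\Psi,Y)$ of $w$ at $y$ and a limiting subjet $(-\nabla_x\Psi,Y')$ at $x$ with $\operatorname{diag}(-Y',Y)\le\nabla^2\Psi$, up to an arbitrarily small error.
\item[(T2)] \cite[Theorem 12.5]{GT}. A uniformly elliptic equation $A(\xi,\partial f):\partial^2f=0$ with H\"older coefficients in a plane disk has a classical solution for any continuous boundary values.
\item[(T3)] \cite[Theorem 9.31]{GT}. Let $U$ solve a uniformly elliptic equation $A(x):\partial^2U=0$ in a half-plane $x_2>0$ and vanish on its boundary. Then the oscillation of $U/x_2$ on half-disks decays like a power of the radius. In particular, a Lipschitz solution is a multiple of $x_2$.
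\end{enumerate}

\subsection{Obstacle and definitions}

In the $I$-chart let the wall line be horizontal, at height $h_B>0$, with the gas above it and $\hat B$ pointing right. Let $F$ be its point nearest to $v_I$. Then $\xi_R$ is right of $F$, and $\hat A$ lies on a ray from the origin. Measure $\vartheta$ clockwise from the vertical and put $\nu_b=(\sin b,\cos b)$. Let $\eta$ be $\sn$ of the signed distance from the wall line, an affine function.

A plane shock with normal $\nu_b$ has $z\cdot n_A\le0$ if and only if $b\ge\vartheta(O)$. For the reflected shocks, $b\in(0,\pi/2)$ and this condition means $\lambda_\pm\ge0$. For $W$ we have $b<0$.

If $\lambda_-\ge0$, put $u_1=u_R$. Otherwise let $u_1$ be the plane shock through $\xi_R$ with $b=\vartheta(O)$. Its angle $\beta_1$ with the wall lies in $(\beta_-,\beta_+)$, so it has $z\cdot n_B<0$.

Let $u_2=q_2\sn(r_2-r)$, where $h_I\sn r_2=\Sigma(q_2)$. Take $q_2$ so large that on the disk $r\le r_0:=\max(r(O),r(\xi_R))$ the function $u_2$ exceeds $u_1$, $u_W$ and the oscillation of $\chi^I$, and that $q_2>|z_I|$ there.

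Omitting $u_W$ when it is undefined, set
\[
\bar u=\min(u_1,u_2,u_W)^+,\qquad \Delta=\overline{\{\bar u>0\}}\subset\overline V,\qquad \underline\chi=\chi^I-\bar u .
\]
The set $\Delta$ is compact and convex. Each of the three functions $u_j$ satisfies $Hu_j\le0$ on $\Delta$, the shock condition on its zero set, and $z\cdot n\le0$ on the walls within $\Delta\setminus Z$. Also $\bar u>0$ on $\hat B\cap\Delta\setminus Z$.

Write $\chi^1=\chi^I-u_1$, and let $\chi_P$ be its value on $P_R$. Then
\begin{equation}\label{min}
\underline\chi\ge\chi^1>\chi_P\quad\text{on $\Delta\setminus Z_R$ near $Z_R$.}
\end{equation}
If $L_R>1$, these points lie inside the sonic circle of $R$. Otherwise $\Delta$ is an acute sector near $\xi_R$ which contains the direction of $\nabla\chi^1$. The same holds for $W$.

The first barrier is a weak circular shock. Let $r_I$ be the sonic radius of $I$.

\begin{proposition}\label{circle}
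There are $r_1>r_I$ and a radial function $u_0\ge0$ on $\{\eta\ge0\}$, positive exactly for $r<r_1$, with the following properties. On its support, $L<1$, $\A:Hu_0\ge0$, $z\cdot n_A=0$ and $z\cdot n_B>0$. At $r=r_1$ we have $z_I\cdot\nabla u_0\le K(|\nabla u_0|)$. Both $u_0$ and $r_1-r_I$ can be made arbitrarily small.
\end{proposition}
\begin{proof}
If $m>c_I$, take $u_0=0$. Otherwise put $s=r_1-r$ and $u_0=\Phi(s)^+$, where
\begin{equation}\label{profile}
\Phi(0)=0,\qquad \Phi'=q=q_0(1+Ns/q_0)^{3/4}e^{Ns}.
\end{equation}
Then $\Phi\le sq$ and
\[
\frac{q'}q=\frac{3/4}{s+q_0/N}+N .
\]
Moreover $q\to0$ uniformly as $q_0\to0$.

For any constant state $\chi^0$ and $\chi=\chi^0-f$, equation \eqref{ss} gives
\begin{equation}\label{id}
\begin{aligned}
\pi-\pi_0&=\omega_0f-\tfrac\kappa2f^2+z_0\cdot\nabla f-\tfrac12|\nabla f|^2,\\
c^2-|z|^2&=2(\B-\B_0)+c_0^2-|z_0|^2-2\omega_0f+\kappa f^2 .
\end{aligned}
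\end{equation}
Here we take $\chi^0=\chi^I$. Since $|z_I|\ge m$, we have $\B-\B_I\ge\delta q$ with a fixed $\delta>0$. Given $q_0$, take $r_1$ so close to $r_I$ that at $r_1$ we have $|z_I|\le\Sigma(q_0)$ and $|z_I|^2-c_I^2\le\delta q_0$.

Let $\omega_s$ be the value of $\omega_I$ at $r_I$. For a small fixed $s_0$ and small $q_0$ we get
\[
c^2-|z|^2\ge\delta q_0+\tfrac32c_I\omega_s s\quad(s\le s_0),
\]
while $c^2-|z|^2$ has a fixed positive lower bound for $s\ge s_0$. Now
\[
\A:Hu_0\ge(1-L^2)q'-q(\ct r+2|\kappa|s).
\]
For $s\le s_0$ and large $N$, we have $(c^2-|z|^2)q'/q\ge\frac98c_I\omega_s$, while $c^2(\ct r+2|\kappa|s)$ is close to $c_I\omega_s$. For $s\ge s_0$ the term $N$ in $q'/q$ dominates. So we fix $s_0$, then $N$, then $q_0$. The wall conditions hold because $z$ is a positive multiple of $z_I$.
\end{proof}

We fix $u_0$ so that $u_1,u_2,u_W>u_0$ on $\{r\le r_1,\ \eta\ge0\}$, the shock lines of $u_1,u_W$ miss the disk $r\le r_1$, and $r_1\ne r(O)$.

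We call $\xi_R$ an \emph{end}. We also call $O$ an end if it is not right of $F$ and $r(O)>r_1$. Constructions are described for $\xi_R$ and are mirrored for $O$.

Let $\Theta$ be smooth, zero on $(-\infty,0]$, positive on $(0,\infty)$, and equal to $1$ on $[\delta,\infty)$. At an end whose reflected state has $L\ge1$, put
\[
a_\Gamma=(1-\eps\Theta(\chi-\chi_P))c_* .
\]
At any other end put $a_\Gamma=(1-\eps)c_*$. We choose $\delta$ below and then take $\eps$ small. In particular, $u_0$ and the strictly subsonic states of $u_R,u_1,u_W$ at their ends are to satisfy $|z|<(1-\eps)c_*$.

Let $E$ be the counterclockwise envelope for $a_\Gamma$. It starts at $\xi_C$ if $L_R>1$, and at the end itself otherwise. We stop it when it reaches a wall or $r=r_1$. If it starts on the wall and does not point strictly into $\eta>0$, we discard it; this cannot happen when $L_R=1$. Otherwise let $\Gamma=P_R\cup E$. At a corner without $W$, let $\Gamma=E$.

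For $x\in E$, let $v_x$ be the center of the state behind the tangent shock. For $x\in P_R$, let $v_x=v_R$.

\begin{proposition}\label{position}
On $E$ we have $u_1\ge0$. If the other end has a reflected shock $U$, then $U>0$ on $\Gamma$ and at all $v_x$, and $U>u_R$ on $Z_R$.
\end{proposition}
\begin{proof}
Continue $E$ through the walls until $r=r_1$. In the $I$-chart it is a convex arc with tangents $\xi\cdot\nu_b=s$. Both $b$ and $s$ decrease along it, and initially $0<b<\pi/2$. For a fixed unit vector $\nu$, the maximum of $\xi\cdot\nu$ on the arc is attained at an endpoint, or at a point with $\nu_b=\nu$, where it equals $s$. Since $E$ starts on the shock $u_1$ and is nowhere stronger than it, $u_1\ge0$ on $E$.

The quantity $z\cdot\nabla\eta+\omega\eta$ has the sign of $\eta(v_x)$. Initially it is nonpositive, because $E$ starts tangent to $R$ or at an angle smaller than that of any reflected shock. Its derivative along $E$ is $(Dz+\omega\tau)\cdot\nabla\eta$. Where it vanishes and $\eta\ge0$, we have $z\cdot\nabla\eta\le0$ and $q\,n\cdot\nabla\eta=-m$. There the derivative is negative by \eqref{Dz}. So $\eta(v_x)\le0$ as long as $b\ge0$, since $E$ is rising then.

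Let $U$ have the line $\xi\cdot\nu_U=s_U$; its normal angle is negative. At $b=0$ we have $\mathsf v(s)\le h_B<\mathsf v(s_U)$. Hence $s<s_U$ for all $b\le0$. As $\xi\cdot\nu_U$ increases initially, $U>0$ on $E$.

Moreover $U(v_x)>0$. For $b\le0$ this follows from $|v_x|<s_U$, and for $b\ge0$ from $v_x\cdot\nu_U\le h_B<s_U$.

Finally, $U-u_R$ is affine with zero normal derivative on the wall. So its sign is constant on each perpendicular to the wall. It is positive at $\xi_C$ and at $\xi_R$, and $Z_R$ lies between their perpendiculars.
\end{proof}

In particular $Z_R$ and $Z_W$ are disjoint, and $\bar u=u_1$ on $Z_R$.

At an end with $L\ge1$, call the component of $\{\underline\chi<\chi_P+2\delta\}$ in $\Delta$ that contains $Z_R$ its \emph{pocket}. By \eqref{min}, for small $\delta$ the pockets are small disjoint neighbourhoods of $Z_R$ and $Z_W$, each missing the other end.

For $x\in\Delta$ and $\chi\ge\underline\chi(x)$, define $a=a_\Gamma(\chi)$ in a pocket and $a=(1-\eps)c_*$ elsewhere. The definitions agree near the edge of a pocket. So \emph{locally $a$ is a smooth function of $\chi$ alone}, and $w$ is always defined locally. Moreover $a<c_*$ outside $Z$.

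\subsection{Function set and barriers}

For a $C^2$ test function $\varphi$, the quantities $z,\A,a$ are computed from $\chi^I-\varphi$.

\begin{definition}
Let $\F$ be the set of locally Lipschitz functions $u$ on $\overline V\setminus Z$ with $0\le u\le\bar u$ that satisfy the following two conditions.
\begin{enumerate}
\item[(F1)] $|z|\le a$ almost everywhere in $\{u>0\}$.
\item[(F2)] Let $x\in\overline{\{u>0\}}\setminus Z$. Suppose that $x\in V$, or that $x\ne O$ is a wall point with $u(x)>0$. If $\varphi$ touches $u$ from above at $x$, relative to $\overline{\{u>0\}}$, then at least one of the following holds at $x$:
\begin{enumerate}
\item[(i)] $|z|\le a$ and $\A:H\varphi\ge0$;
\item[(ii)] $x$ is on a wall and $z\cdot n\ge0$;
\item[(iii)] $u=0$ and $z_I\cdot\nabla\varphi\le K(|\nabla\varphi|)$.
\end{enumerate}
\end{enumerate}
\end{definition}

By Proposition \ref{circle}, $u_0\in\F$. On $\Gamma$ prescribe the values $w_0=w^R$ on $P_R$ and $w_0=w^I$ on $E$. Put
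\[
w_\Gamma(y)=\min_{x\in\Gamma}\big(w_0(x)+d(x,y)\big).
\]
Let $u_\Gamma\ge0$ correspond to $\min(w^I,w_\Gamma)$.

\begin{proposition}\label{barrier}
$\max(u_\Gamma,u_0)\in\F$.
\end{proposition}
\begin{proof}
Until Step 5 we use $a_\Gamma$ in place of $a$. Then (F1) is clear.

\emph{Step 1: the obstacles $u_1$ and $u_2$.}
By \eqref{half}, $|\nabla w^1|\le1$ on the disk $\{w^1\ge\min w_0\}$. So $\max(w^1,\min w_0)$ is $1$-Lipschitz. By Proposition \ref{position} it is at most $w_0$ on $\Gamma$, hence at most $w_\Gamma$ everywhere. This gives $u_\Gamma\le u_1^+$. Since $w_\Gamma\ge\min w_0$, the support of $u_\Gamma$ lies in $r\le r_0$, and $u_\Gamma\le u_2^+$.

\emph{Step 2: (F2) where $u_\Gamma>u_0$.}
Let $y\notin Z$ be such a point and $x$ a minimizer. Let $\ell=d(x,y)$, and let $e$ be the direction of the segment from $x$ to $y$. The cone $w_0(x)+d(x,\cdot)$ touches $w_\Gamma$ from above at $y$. If $y$ is on a wall, convexity of $V$ gives $e\cdot n\ge0$, hence (ii).

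Let $y\in V$. We claim that $e=z/a$ at $x$, where $z$ belongs to $R$ or to the envelope.

The point $x$ is not a terminal point with $r=r_1$. The cone from such a point gives a function below $u_0$, since $u_0$ satisfies (F1) and $w^I\le w^I(x)$ for $r\ge r_1$.

If $x\in P_R\setminus E$, the first variation shows that $x$ is not on the wall and that $e$ is radial. Outward rays run in $Z\cup\{u_R\le0\}$, so $e$ points inward.

If $x\in E$, then $z_I\cdot e>a$ by \eqref{half}. The arc of such directions contains $z/a$ but not $\pm\tau$. So on this arc $e\cdot n>0$, and $e\cdot\tau=T/a$ only for $e=z/a$. At inner points of $E$ the first variation gives this equality. There remain the two endpoints.
\begin{itemize}
\item At a terminal point on a wall, the first variation gives $e\cdot\tau\ge T/a$. Then $e$ lies between $z_I$ and $\tau$. Both have nonnegative outer normal component, which contradicts $y\in V$.
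\item At the initial point, $e$ lies between $z$ and $-\tau$. If that point is on the wall, we get the same contradiction. If it is $\xi_C$, the arc $P_R$ leaves it in the direction $-e'$. Varying $x$ along $P_R$ gives $e\cdot e'\ge0$, so $e=z/a$.
\end{itemize}
This proves the claim.

Near $x$, on at least one side, $w_0$ is the restriction of a function $\hat w$ with gradient $e$ and Hessian $-\varkappa e'\otimes e'$. Here $\varkappa\ge\ct\RR(w_0(x),1)$, by \eqref{env} on $E$ and with equality on $P_R$. Minimality of $x$ gives $\ct\ell\ge\varkappa\ge\omega/a=\ct d(x,v_x)$. Thus
\begin{equation}\label{focal}
y\in[x,v_x].
\end{equation}

Let $\tilde\varphi$ touch $w_\Gamma$ from below at $y$, and put $R=\RR(w_\Gamma(y),1)$. By \eqref{gnl}, $\varkappa\ge\ct(R+\ell)$. Expand the inequality $\tilde\varphi(y')\le\hat w(x')+d(x',y')$ to second order. One-sided variations of $x'$ suffice, since quadratic forms are even. With the displacements in \eqref{jac} we obtain
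\[
\nabla^2\tilde\varphi\le-\ct R\;e'\otimes e' .
\]
By \eqref{weq}, this gives (i).

\emph{Step 3: the free boundary.}
Where $u_0\ge u_\Gamma$ and $r\le r_1$, (F2) follows from Proposition \ref{circle}. So let $y\in V\cap\partial\{u_\Gamma>0\}$ with $r>r_1$.

If $y\in E$, then $u_\Gamma\ge\hat u^+$ near $y$, and $\hat u$ satisfies the shock condition. If $y\notin E$, let $\hat u\le u_\Gamma$ come from the cone of a minimizer. As $w_0(x)\le w^I(x)$, \eqref{half} gives $z_I\cdot e\le a$ at $y$. Then $\nabla\hat u=z_I-ae\ne0$ satisfies
\[
z_I\cdot\nabla\hat u\le|\nabla\hat u|^2\le K(|\nabla\hat u|).
\]
In both cases a test function has gradient $\mu\nabla\hat u$ with $\mu\ge1$. Now (iii) follows from \eqref{dS}.

\emph{Step 4: the shock $U$ of the other end.}
If $U$ exists, $E$ does not terminate on $\hat A$. So Steps 2 and 3 hold with $V$ replaced by the half-plane $\eta>0$.

Put $\tilde u=\max(u_\Gamma,u_0)$. By \eqref{focal} and Proposition \ref{position}, $U>0$ on the closure of $\{\tilde u>0\}\setminus Z_R$, and $U>\tilde u$ on $P_R$. Suppose $\tilde u>U$ somewhere on this closure. For small $\eps'>0$, the function $\tilde u-U-\eps'\chi^I$ then has a positive maximum at a point with $\tilde u>U$. The resulting test function has $H\varphi<0$, and on the wall $z\cdot n_B=-\eps'm<0$. This contradicts (F2). So $\tilde u\le\bar u$.

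\emph{Step 5: the function $a$.}
Suppose $u_\Gamma(y)>0$. Go along $\Gamma$ from the initial point of $E$ to a minimizer $x$, and then straight to $y$. By \eqref{half} this path stays in $\Delta$. The values of $\chi$ along it are nondecreasing and at least $\underline\chi$.

So if $y$ lies in a pocket and $\chi(y)$ is below that pocket's level $\chi_P+\delta$, the whole path lies in it. Conversely, if $\Gamma$ has a pocket and $\chi(y)<\chi_P+\delta$, the path never leaves that pocket. Hence $a=a_\Gamma$ at $y$.
\end{proof}

The set $\F$ is closed under maxima, and its members are uniformly Lipschitz. Conditions (F1) and (F2) pass to increasing limits, because a strict contact point is a limit of contact points. So from now on let
\[
u=\sup\F\in\F .
\]
Extend $u$ by $\bar u$ on $Z$. It is continuous, because $u_\Gamma=\bar u$ on the sonic arcs. Put $\Omega=\{u>0\}\setminus Z$.

\begin{proposition}\label{super}
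Let $x\in(V\cup\Delta)\setminus Z$. No $\varphi$ touching $u$ from below at $x$ has all of the following properties:
\begin{itemize}
\item $|z|<a$;
\item $z\cdot n>0$ for every wall through $x$;
\item $z_I\cdot\nabla\varphi<K(|\nabla\varphi|)$, if $u(x)=0$;
\item $\A:H\varphi>0$, if $x\in\Omega\cap V$.
\end{itemize}
At wall points of $\Omega$ the first property can be omitted.
\end{proposition}
\begin{proof}
We first arrange that $\A:H\varphi>0$ in all cases. If $u(x)=0$, replace $\varphi$ by $(1-\eps')\varphi+N\varphi^2$ with $N$ large. At a wall point of $\Omega$, the direction $-z$ points into $V$, so (F1) gives $|z|\le a$. Replace $\varphi$ by $\varphi-\eps'd_0+Nd_0^2$, where $d_0$ is the distance to a wall through $x$. Then $|z|<a$ as well.

If $u(x)<\bar u(x)$, replace $u$ near $x$ by $\max(u,\varphi-\eps'd(x,\cdot)^2+\delta')$. For $\delta'\ll\eps'\ll1$ this is a larger member of $\F$, which is impossible.

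If $x\notin\Delta$, then $\nabla\varphi=0$ and the third property fails. Otherwise $\varphi$ touches some $u_j^+$ from below, with $u_j(x)\ge0$. Thus $\nabla\varphi=\mu\nabla u_j+\mathbf n$, where $0\le\mu\le1$ and $\mathbf n$ is a nonnegative combination of the outer normals at $x$. Here $\mu=1$ if $u_j(x)>0$.

In $V$ this contradicts either $Hu_j\le0$ or the shock condition for $u_j$ together with \eqref{dS}. On the walls it gives $z\cdot n\le0$ for some wall. For the case $u_j(x)=0$, note that $x$ is then on $\hat A$, where $z_I\cdot n_A=0$.
\end{proof}

\subsection{Pseudo-Mach number control}

Call a segment with direction $e$ \emph{saturated} if $\partial_ew=1$ along it.

\begin{proposition}\label{interior}
The set $\Omega\cap V$ contains no saturated segment. The function $u$ is smooth in $\Omega\setminus\{O\}$ and satisfies the equation and the slip condition there.
\end{proposition}
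\begin{proof}
\emph{Step 1.} Let $\mathcal D\subset\Omega\cap V$ be a small closed disk with center $x_0$. Suppose $w(y)<w(x_0)+d(x_0,y)$ on $\partial\mathcal D$. We show that $w$ has Lipschitz constant less than $1$ near $x_0$.

Put $\Lambda(x)=1-\mu(\varrho^2-d(x,x_0)^2)$. It suffices to prove
\[
w(y)-w(x)-\Lambda(x)d(x,y)\le0\quad\text{on }\mathcal D\times\mathcal D
\]
for small $\varrho,\mu>0$. Suppose there is a positive maximum at $(x,y)$. Since $w$ is $1$-Lipschitz, $\Lambda:=\Lambda(x)<1$, and so $d(x,x_0)<\varrho$. For small $\varrho$, the hypothesis keeps $y$ off $\partial\mathcal D$.

Let $\ell=d(x,y)$, and use a parallel frame $e,e'$ along the segment. By (T1) we obtain a superjet $(\Lambda e,Y)$ at $y$ and a subjet $(\Lambda e+O(\mu\ell),Y')$ at $x$. Put $R=\RR(w(y),\Lambda)$ and $R_x=\RR(w(x),\Lambda)$. Proposition \ref{super}, (F2) and \eqref{weq} give
\[
\A_y:Y\ge-\ct R,\qquad \A_x:Y'\le-\ct R_x+O(\mu\ell).
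\]
Test the matrix inequality with the two pairs
\[
\big(\sn(R+\ell)\A_x^{1/2}\mathbf e,\ \sn(R)\A_y^{1/2}\mathbf e\big),\qquad \mathbf e=e,e'.
\]
As $a<c_*$ on $\mathcal D$, the square root is Lipschitz. So the members of each pair differ by $O(\ell)$. Up to $O(\mu\ell)$, their normal components vanish for $\mathbf e=e$ and are those of \eqref{jac} for $\mathbf e=e'$. Adding the two inequalities yields
\[
\sn^2(R+\ell)\big(\ct R_x-\ct(R+\ell)\big)\le O(\mu\ell).
\]
But $0<w(y)-w(x)\le\ell$, so \eqref{gnl} gives $R_x\le R+(1-\delta')\ell$ with $\delta'>0$ independent of $\mu$. For small $\mu$ this is a contradiction.

\emph{Step 2.} Suppose there is a saturated segment. Prolong it forward as far as possible in $\Omega\cap V$, to an endpoint $y$. Let $x_0$ be a point of the segment close to $y$. Since $\chi$ increases along the segment, \eqref{min} shows $y\notin Z$.

If $y\in\Omega\cap V$, take a disk about $x_0$ of radius slightly larger than $d(x_0,y)$. No saturated segment from $x_0$ reaches its boundary: it would have to continue the given one without a bend. So Step 1 applies and contradicts saturation at $x_0$.

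Otherwise let $\hat u$ correspond to the cone $w(x_0)+d(x_0,\cdot)$. At $y$ it has $z=ae$, and $e\cdot n>0$ for each wall through $y$. If $u(y)>0$, then $\hat u$ touches $u$ from below, contradicting Proposition \ref{super}.

If $u(y)=0$, then \eqref{half} gives $z_I\cdot e<a$ at $y$. So both $w$ and $w^I$ have slope at most $1$ on the segments from $x_0$ to points near $y$, and again $\hat u\le u$. The function $\varphi=(1-\eps')\hat u$ has $|z|<a$ and $z\cdot\nabla\varphi<0$. Hence $z_I\cdot\nabla\varphi<K(|\nabla\varphi|)$, and Proposition \ref{super} is contradicted once more.

\emph{Step 3.} Now Step 1 applies at every point of $\Omega\cap V$. By (F2) and Proposition \ref{super}, $u$ is a viscosity solution there.

In a chart, insert the Lipschitz function $\chi$ into the coefficients and truncate $z$ at $|z|=a$. This gives a uniformly elliptic equation for $u/t$ of the form (T2). By the strong maximum principle, $u/t$ equals the classical solution with the same boundary values on a small disk. Schauder estimates give smoothness.

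At a wall point of $\Omega\setminus\{O\}$, no test function touches $\chi$ from above with $z\cdot n>0$, by Proposition \ref{super}. None touches it from below with $z\cdot n<0$, since adding $\eps'd_0-Nd_0^2$ to $\varphi$ would violate (F2).

So a test function for the even extension of $\chi$ has zero normal derivative, and we may symmetrize it. Perturbing it by a small multiple of $d_0$ moves the contact point off the wall. Thus the extension is a viscosity solution too, and the preceding argument applies.
\end{proof}

\subsection{Shock location}

For $r\ge r_1$ we have $|z_I|>c_*(\chi^I)$. So (F1), together with the explicit form of $u$ on $Z$, gives $\delta'>0$ such that
\begin{equation}\label{mono}
\partial_ru\le-\delta'\quad\text{almost everywhere in }\{0<u<\delta',\ r\ge r_1\}.
\end{equation}
Also $u>0$ for $r<r_1$. Hence, once $u$ vanishes on a ray from $v_I$, it stays zero.

\begin{proposition}\label{location}
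We have $u>0$ on $\hat B$ strictly between $O$ and $\xi_R$. Unless we are in the attached case, also $u(O)>0$. Property (c) of Definition \ref{global} holds.
\end{proposition}
\begin{proof}
\emph{Step 1: the wall.} Consider wall points of $\Delta\setminus Z$ that are not left of $F$; the others are symmetric. Suppose $X<a$ and $u=0$ at such a point. The function $\varphi=-q\eta$, with $q$ slightly below $m$, contradicts Proposition \ref{super}. This includes $O$ if it is right of $F$, because the corner is then acute and $z\cdot n_A>0$. By \eqref{half}, if $X<a$ at one point, the same holds at all points closer to $F$.

If a counterclockwise envelope at a wall point does not point strictly into $\eta>0$, then $X\le T<a$ there. So we are done if $E$ was discarded.

Otherwise $u>0$ just downstream of $E$ and of the straight shock in $Z_R$. By \eqref{mono}, $u>0$ at all wall points with the same polar angles. If $E$ terminates on $\hat A$, nothing is left. If it terminates on $\hat B$, the remaining points have $X<a$. Otherwise they have $r<r_1$.

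\emph{Step 2: sonic arcs.} On a sonic arc, (c) follows from $u_\Gamma\le u\le u_R^+$. Indeed, the eikonal functions of $P_R$ and $E$ have the gradient of $u_R$ there, and together they cover the region next to the arc.

\emph{Step 3: lower bounds at the other ends.} It remains to consider ends with $L\le1$, and the end $O$ when $W$ does not exist. In the last case assume $u(O)=0$.

Let $\mathcal U$ be the set of limits of $u(\varrho\,\cdot)/\varrho$, $\varrho\to0$, in normal coordinates at the end. It is compact and dilation invariant. By \eqref{mono} the supports converge too. Away from the origin, each $U\in\mathcal U$ inherits (F1), (F2) and Proposition \ref{super} with frozen coefficients. Where positive it is a viscosity solution.

Let $U_\beta$ be the linear function of the shock at angle $\beta$, and $C_\beta$ the closed sector between that shock and the wall. Let $\beta_0$ be the angle of $E$, or $0$ if $E$ was discarded. Then $U\ge U_{\beta_0}$ on $C_{\beta_0}$, since the rays from $E$ cover this sector. For a sonic end, $\beta_0=\beta_-$.

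For the other ends, suppose that $U\ge U_\beta$ on $C_\beta$, where $U_\beta$ has $|z|\le a$ and $z\cdot n_B>0$. We claim that $U>U_\beta$ on $C_\beta\setminus\{0\}$.
\begin{itemize}
\item On the wall this follows from Proposition \ref{super}. For $\beta=0$ use the test function of Step 1.
\item Inside the sector it follows from the strong maximum principle.
\item At a contact point on the shock, Hopf's barrier gives a lower test function with the same normal and a slightly larger slope. This has $|z|<a$ and contradicts Proposition \ref{super}.
\end{itemize}
By compactness on the unit circle, the set of $\beta$ for which the bound holds for all $U\in\mathcal U$ is open. It is also closed.

At a transonic end we thus reach $U\ge U_{\beta_-}^+$. At $O$ without $W$, all angles in $[\beta_0,\pi/2)$ that give shocks have $z\cdot n_B>0$. So we reach an angle $\beta$ slightly beyond that of the normal shock. Then $U_\beta$ has $|z|<a$ and $z\cdot n_A>0$. For small $\eps'$, the function $(1+\eps')U_\beta$ touches $u$ from below at $O$. This contradicts Proposition \ref{super}, so $u(O)>0$.

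\emph{Step 4: upper bounds.} These come from the obstacle unless $u_1\ne u_R$. In that case we know $U\le U_{\beta_1}^+$. For $\beta\in(\beta_-,\beta_1]$, the state $U_\beta$ is strictly subsonic and has $z\cdot n_B<0$.

If $U\le U_\beta^+$, then $U<U_\beta$ on $\overline{\{U>0\}}\setminus\{0\}$. On the wall use (F2), and inside use the strong maximum principle. At a contact point on the shock, let $\mathsf h$ be Hopf's barrier for a small disk in $C_\beta$ tangent there. Then $U-U_\beta+\eps'\mathsf h$ has a nearby maximum relative to $\overline{\{U>0\}}$, at which both (i) and (iii) fail.

As before, $\beta$ can be lowered to $\beta_-$. So $\mathcal U=\{U_{\beta_-}^+\}$, which is (c).
\end{proof}

By \eqref{mono} and Proposition \ref{location}, $\{u>0\}=\overline V\cap\{r<s(\vartheta)\}$ for a Lipschitz function $s$ on $[\vartheta(O),\vartheta(\xi_R)]$. This is property (b). Let $S$ be the part of the graph outside $Z$.

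\subsection{Shock normal control and regularity}

\begin{proposition}\label{normal}
Almost everywhere on $S$ we have $|s'|\le f$. That is, the exact shock tangent to $S$ has $|z|\le a$.
\end{proposition}
\begin{proof}
Suppose $s'>f$ on a set of positive measure; the case $s'<-f$ is symmetric. Then $\int(s'/f-1)\,d\vartheta$, restricted to the part of $\overline S$ left of a suitable point, has its minimum at some other point $x$. Near $x$, the counterclockwise envelope through $x$ lies on or inside $S$, as far as $S$ extends.

The point $x$ is not an endpoint on $Z_W$. Otherwise $r$ would increase along $S$ away from $x$, whereas it decreases along the shock $W$, which bounds $\Omega$. So $x\in V$ or $x\in\hat A\setminus\{O\}$.

Let $\hat u$ be the eikonal function of this envelope. At $\hat A$ it has $z\cdot n_A>0$, so points of $\overline V$ near $x$ are reached by rays that start in $\overline V$. These rays enter $\Omega$, and (F1) gives $\hat u\le u$. Since they are not saturated, $\hat u<u$ wherever $\hat u>0$.

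Put $\mathsf h=\hat u-d(x,\cdot)^2$, and fix a small neighbourhood of $x$ in $\overline V$. For small $\eps'$, the function $u-\hat u-\eps'\mathsf h$ is positive on its outer boundary and zero at $x$. Its minimum is attained where $\mathsf h\ge0$, hence at $x$ or in $\Omega$.

The resulting test function has $\A:H\varphi>0$ by \eqref{env}. It has $|z|<a$ because $z\cdot\nabla\mathsf h>0$. At $x$ it is steeper than the exact shock. This contradicts Proposition \ref{super}.
\end{proof}

\begin{proposition}\label{shock}
$S$ is a smooth admissible shock, and $u$ is smooth up to it.
\end{proposition}
\begin{proof}
Let $x\in S\cap V$ be a point of differentiability at which Proposition \ref{normal} holds. Let $n$ be the normal and $q_x$ the jump of the exact tangent shock. Write $x_n,x_\tau$ for normal coordinates.

By \eqref{mono} and interior estimates, every blow-up at $x$ is a positive Lipschitz solution of a uniformly elliptic equation in $x_n>0$, and it vanishes for $x_n\le0$. By (T3) it is $qx_n^+$, with $|z_I-qn|\le a$.

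Suppose $q\ne q_x$, and take $q'$ strictly between them. Then $|z_I-q'n|<a$. If $q<q_x$, the function $q'x_n-Nx_n^2+x_\tau^2$ touches the blow-up strictly from above and violates (F2). If $q>q_x$, the function $q'x_n+Nx_n^2-x_\tau^2$ touches it strictly from below and violates Proposition \ref{super}.

So $\nabla u\to q_xn$ nontangentially almost everywhere on $S$. Apply the divergence theorem on $\{r<s(\vartheta)-\delta'\}$ and let $\delta'\to0$. For test functions $\zeta$ supported near a point of $S$ this gives
\begin{equation}\label{weak}
\int_\Omega(\rho z-\rho_Iz_I)\cdot\nabla\zeta-2(\rho\omega-\rho_I\omega_I)\zeta=0 .
\end{equation}
At $\hat A$ we first reflect evenly.

We finish with the partial hodograph transform \cite{KN}. Choose coordinates with $\partial_2$ along $z_I$ at the given point. Nearby, $\partial u$ lies in a fixed convex set of strictly subsonic gradients with $\partial_2u>0$. Take $y=(x_1,u)$ as independent variables and $Y=x_2$ as unknown. The set of possible $\partial Y$ is a projective image of a convex set, hence convex.

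Equation \eqref{weak} becomes a divergence form equation in a half-disk with homogeneous conormal condition. If $J$ is the original flux, the new flux is $\mathsf MJ$, where
\[
\mathsf M=\begin{pmatrix}Y_2&0\\-Y_1&1\end{pmatrix}.
\]
Its derivative with respect to $\partial Y$ is $-Y_2^{-2}\mathsf M(\partial J/\partial(\partial u))\mathsf M^T$ plus an antisymmetric matrix. So the problem is uniformly elliptic.

Tangential difference quotients and the De Giorgi--Nash estimate give $Y_1\in C^\alpha$, with the corresponding Morrey bound for $\partial Y_1$. The equation controls $Y_{22}$, so $Y\in C^{1,\alpha}$. Schauder estimates give $Y\in C^\infty$. The shock is admissible since $q_x>0$.
\end{proof}

\subsection{Construction of the entire flow}

\begin{proof}[Proof of Theorem \ref{main}, existence]
The sector between the incident shock and $\hat B$ lies in $\{u_1\le0\}$, because $\beta_Q>\pi/2$. Define $\phi=\phi^Q$ there and $\phi=\phi^I-u$ elsewhere. Properties (a)--(d) follow from Propositions \ref{interior}, \ref{location} and \ref{shock}, together with $a<c_*$ outside $Z$.

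It remains to check the weak form across a sonic arc. Let $d_P$ be the distance from the arc. The barriers give $\chi=\chi_P+c_Rd_P+O(d_P^2)$, and (F1) gives $|z|\le c_R+O(d_P)$. So $z-c_R\nabla d_P$ tends to zero in the mean over the strips $0<d_P<\delta'$. Hence the mass flux matches that of $R$.

The finitely many corner points contribute nothing, since the flux is bounded. Outside a bounded set of $\xi$ the flow consists of $I$, $Q$ and the incident shock. This yields the initial data.
\end{proof}

\begin{remark}
The curved shock is everywhere at least as strong as the envelope through the same point, so it never vanishes. It meets $\hat A$ at a right angle, except in the attached case. That case does occur, since the local pattern at $\xi_R$ does not depend on $\theta$.
\end{remark}

\section{Non-existence}\label{non}

\begin{proof}[Proof of Theorem \ref{main}, necessity]
Suppose \eqref{crit} fails and a global RR exists. Since $\lambda_-<0$, the corner lies right of $v_R$. So it is acute, and the shock is not attached.

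Use the original chart, centered at $O$, and put $f=\psi^I-\psi$. It solves an elliptic equation without lower order terms. Let $U=\psi^I-\psi^R$ if $L_R>1$. Otherwise let $U$ be the plane shock whose downstream state is at rest. In both cases
\[
\partial U=(\lambda_I,0)-\lambda e_B,\qquad \lambda_I>0\ge\lambda .
\]
The function $U$ decreases along $\hat B$, and therefore also along $\hat A$. On both walls $\partial_n(f-U)\ge0$.

\emph{Step 1: a negative minimum of $f-U$ on $\overline\Omega$ is attained on $Z$.}
Suppose the minimum $-\delta'<0$ is attained only outside $Z$. Subtract $\eps'(|\xi|^\alpha+\xi\cdot e_0)$, where $e_0$ bisects $V$ and $\alpha<1$ is close to $1$. For small $\eps'$ the minimum stays in a fixed set on which the equation is uniformly elliptic.

The minimum cannot be at $O$, since $f$ is Lipschitz. It cannot be in the interior, since $|\xi|^\alpha$ is a strict subsolution. It cannot be on a wall, since $e_0\cdot n<0$. So it lies on $S$.

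Letting $\eps'\to0$, we find $x\in S$ with
\[
U-\delta'=\mu U_x,\qquad \mu\le1,
\]
where $U_x$ is the plane shock tangent at $x$. Since $U(v_I)>U(O)>U(x)=\delta'$, we have $\mu>0$. Evaluating the norms at $O$ gives $\mu\|U_x\|\ge\|U\|$. By \eqref{dS},
\[
\mu K(\|U_x\|)\ge K(\|U\|)=[\chi^I,U]>[\chi^I,U-\delta']=\mu K(\|U_x\|),
\]
where functions in the chart are multiplied by $t$ before taking brackets or norms. This is a contradiction.

\emph{Step 2: $L_R\le1$.}
Now $\lambda_+\le0$, so $U$ is at least as strong as the strong reflected shock. By Proposition \ref{polar} it cannot meet $\hat B$ before $\xi_R$. Hence $(f-U)(\xi_R)\le0$. By (c), the derivative of $f-U$ at $\xi_R$ in the direction $-e_B$ is $\lambda_-<0$. So the minimum is negative and is not attained on $Z=\{\xi_R\}$. This contradicts Step 1.

\emph{Step 3: $L_R>1$.}
Since $f=U$ on $P_R$, Step 1 gives $\tilde f:=u-u_R\ge0$ in $\Omega$. The state $R$ violates the slip condition on $\hat A$. So $\tilde f>0$ in $\Omega\cap V$, by the strong maximum principle.

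Fix an inner point $x$ of $P_R$, and let $y$ be the angle about $v_R$ measured from $x$. Put $s=d_P-\mu y^2$, and consider the lens $\{s\ge0,\ d_P\le d_1\}$, with first $\mu$ and then $d_1$ small. Take $\Phi$ from \eqref{profile}, with $N$ large and then $q_0$ small. Then $\tilde f\ge\Phi(s)$ on the boundary of the lens.

At a negative interior minimum of $\tilde f-\Phi(s)$ we would have $\nabla\tilde f=q\nabla s$ and $0\le\tilde f\le sq$. With $\omega_s=\omega_R(x)$, the identities \eqref{id} for the state $R$ then give
\[
c^2-|z|^2\ge\delta''q_0+\tfrac32c_R\omega_ss
\]
for a fixed $\delta''>0$. Since $|\nabla s|\ge1$, it follows that
\[
0=\A:H\tilde f\ge(1-L^2)q'-(1+o(1))\frac{\omega_s}{c_R}q\ge\Big(\frac18-o(1)\Big)\frac{\omega_s}{c_R}q>0 .
\]
This is impossible, so $\tilde f\ge\Phi(s)$ in the lens. But $\Phi'(0)=q_0>0$, which contradicts (c) at $x$.
\end{proof}

\begin{thebibliography}{99}
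\bibitem{BCF} M. Bae, G.-Q. Chen, M. Feldman, \emph{Prandtl--Meyer reflection configurations, transonic shocks, and free boundary problems}, arXiv:1901.05916.
\bibitem{BS} R. Bartnik, L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982).
\bibitem{Ca} L. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries III}, Ann. Scuola Norm. Sup. Pisa 15 (1988).
\bibitem{CCHLW} G.-Q. Chen, A. Cliffe, F. Huang, S. Liu, Q. Wang, \emph{Global solutions of the two-dimensional Riemann problem with four-shock interactions for the Euler equations for potential flow}, arXiv:2305.15224.
\bibitem{CF10} G.-Q. Chen, M. Feldman, \emph{Global solutions of shock reflection by large-angle wedges for potential flow}, Ann. of Math. 171 (2010).
\bibitem{CF18} G.-Q. Chen, M. Feldman, \emph{The Mathematics of Shock Reflection-Diffraction and von Neumann's Conjectures}, Ann. of Math. Studies 197, Princeton, 2018.
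\bibitem{CFX} G.-Q. Chen, M. Feldman, W. Xiang, \emph{Uniqueness and stability for the shock reflection-diffraction problem for potential flow}, arXiv:1904.00114.
\bibitem{Ch} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, EMS, 2007.
\bibitem{CIL} M. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{E09a} V. Elling, \emph{Counterexamples to the sonic criterion}, arXiv:0810.2137.
\bibitem{E09b} V. Elling, \emph{Instability of strong regular reflection and counterexamples to the detachment criterion}, arXiv:0908.0106.
\bibitem{E10} V. Elling, \emph{Regular reflection in self-similar potential flow and the sonic criterion}, Commun. Math. Anal. 8 (2010), 22--69; arXiv:0710.0104.
\bibitem{E12} V. Elling, \emph{Non-existence of strong regular reflections in self-similar potential flow}, arXiv:1104.0330.
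\bibitem{E22} V. Elling, \emph{Shock polars for non-polytropic compressible potential flow}, Commun. Pure Appl. Anal. 21 (2022).
\bibitem{EL05} V. Elling, T.-P. Liu, \emph{The ellipticity principle for self-similar potential flows}, J. Hyperbolic Differ. Equ. 2 (2005).
\bibitem{EL08} V. Elling, T.-P. Liu, \emph{Supersonic flow onto a solid wedge}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{GBRB} J. Granot, P. Bera, M. Rabinovich, P. Beniamini, \emph{Oblique collision of a relativistic cold shell with an ideal reflecting wall}, arXiv:2609.07417.
\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).
\bibitem{KN} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977).
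\end{thebibliography}

\end{document}
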